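\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\def\zz{{\mathbb Z}}
\def\qq{{\mathbb Q}}
\def\rr{{\mathbb R}}
\def\calc{\mathcal{C}}
\def\cald{\mathcal{D}}
\def\cale{\mathcal{E}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Homotopy ribbon disks and alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An alternating knot that bounds a locally flat homotopy ribbon disk in the four-ball also bounds a smooth disk in a homotopy four-ball. Hence an alternating knot that is topologically but not smoothly slice would disprove either the homotopy ribbon slice conjecture or the smooth four-dimensional Poincar\'e conjecture.
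\end{abstract}

\maketitle

\section{Introduction}

Write $\calc_a$ and $\calc_{ts}$ for the subgroups of the smooth concordance group formed by the classes of alternating knots and of topologically slice knots. Friedl, Livingston and Zentner~\cite{flz} proved that $\calc_{ts}/(\calc_{ts}\cap\calc_a)$ is infinitely generated. They asked whether $\calc_{ts}\cap\calc_a$ is nonzero, that is, whether an alternating knot can be topologically slice without being smoothly slice. Dunfield and Gong~\cite{dg} showed that there is no prime example with at most 19 crossings, and they conjecture that there is no prime example at all.

A locally flat disk $\Delta\subset B^4$ bounded by $K$ is \emph{homotopy ribbon} if $\pi_1(S^3-K)\to\pi_1(B^4-\Delta)$ is onto. We then call $K$ \emph{topologically homotopy ribbon}. The disks constructed by Freedman~\cite{fq} and by Friedl--Teichner~\cite{ft} have this property. The \emph{homotopy ribbon slice conjecture} asserts that every topologically slice knot bounds such a disk; see~\cite{cp}. We prove the following.

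\begin{theorem}\label{thm:alt}
Every alternating knot that is topologically homotopy ribbon bounds a smooth disk in a smooth homotopy four-ball.
\end{theorem}

Nothing of the kind holds for arbitrary knots. The positive untwisted Whitehead double of the right-handed trefoil is topologically homotopy ribbon, but it has $\tau=1$~\cite{liv} and so bounds no smooth disk in any homology ball.

Theorem~\ref{thm:alt} is a case of the next result. Call a surface \emph{special} if it comes from Seifert's algorithm applied to a connected special alternating diagram. Every alternating knot, and more generally every homogeneous knot, bounds an iterated Murasugi sum of special surfaces~\cite{cromwell}.

\begin{theorem}\label{thm:main}
Let $K$ bound an iterated Murasugi sum of special surfaces and fiber surfaces, and let $Y$ be the zero-surgery on $K$. If $K$ is topologically homotopy ribbon, then $Y$ bounds a smooth, compact, aspherical four-manifold $X_0$ such that
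\begin{enumerate}
\item $X_0$ has the integral homology of a circle, and
\item $\pi_1(Y)\to\pi_1(X_0)$ is onto.
\end{enumerate}
In particular, $K$ bounds a smooth homotopy ribbon disk in a smooth homotopy four-ball.
\end{theorem}

This reduces the question of~\cite{flz} to two standard conjectures, neither of which concerns alternating knots.

\begin{corollary}\label{cor:question}
If an alternating knot is topologically slice but not smoothly slice, then either it is a counterexample to the homotopy ribbon slice conjecture, or there is an exotic four-sphere. If both conjectures hold, then $\calc_{ts}\cap\calc_a=0$.
\end{corollary}

We do not prove $\calc_{ts}\cap\calc_a=0$ unconditionally. The following consequence depends on no conjecture. It says that for alternating knots, the smooth obstructions coming from branched covers already obstruct locally flat homotopy ribbon disks.

\begin{corollary}\label{cor:covers}
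If an alternating knot is topologically homotopy ribbon, then each of its cyclic branched covers of prime power order bounds a smooth rational homology ball. In particular, the Goeritz lattices of an alternating diagram embed in the standard lattices of the same rank.
\end{corollary}

The closest earlier result is that of Casson and Gordon~\cite{cg}, who proved Theorem~\ref{thm:main} for fibered knots by extending the closed monodromy over a handlebody. Their theorem has been extended to concordances of fibered knots; see Agol--Ren~\cite{ar}. Miller and Zupan~\cite{mz} gave an analogue for knots that are not fibered, but it starts from a smooth handle decomposition of the disk exterior, whereas here the smooth structure has to be built. A gap between the two categories does occur for the four-genus of alternating knots~\cite{fm}.

Our proof has three parts. First, a finite portion of the infinite cyclic cover of $Y$ carries a circle-valued function without critical points, whose cohomology class extends over the cover of the disk exterior. This uses Juh\'asz's sutured Floer polytope~\cite{juhasz2}, as in Altman's work on depth one foliations~\cite{altman}. Second, the level sets of this function have planar covers. The argument uses noncommutative linking numbers in the manner of Cochran--Orr--Teichner~\cite{cot}, together with an Euler characteristic count like that of Kochloukova~\cite{koch}. Maskit's planarity theorem~\cite{maskit} then fills the level sets with compression bodies. Third, the compression bodies produce a three-manifold bounded by the capped-off Seifert surface. We show that it is independent of all choices, and it takes the place of the Casson--Gordon handlebody.

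\section{Flows in the infinite cyclic cover}\label{sec:flows}

Fix a knot $K$ and a Seifert surface $F$ as in Theorem~\ref{thm:main}, with summands $F_1,\dots,F_r$. We may assume that $F$ has positive genus. Let $X$ be the exterior of a homotopy ribbon disk for $K$. It is a compact topological manifold with the homology of a circle, $\partial X=Y$, and $\pi_1(Y)\to\pi_1(X)$ is onto.

Let $Y_\infty\subset X_\infty$ be the infinite cyclic covers. Cap off $F$ to a closed surface in $Y$, and let $S_k$, $k\in\zz$, be its consecutive lifts. For $k<l$, the part $M_{[k,l]}$ of $Y_\infty$ between $S_k$ and $S_l$ is a \emph{stack}. A stack with $l=k+1$ is a \emph{layer}.

\subsection{The group $\Gamma$}
Put $\Pi_0=\pi_1(X)$ and $\Pi_{\beta+1}=\ker(\Pi_\beta\to H_1(\Pi_\beta;\qq))$, and take intersections at limit ordinals. This series stops at a normal subgroup $\Pi_\infty$ with $H_1(\Pi_\infty;\qq)=0$. Define
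$$\Gamma=\pi_1(X)/\Pi_\infty,\qquad G=\ker(\Gamma\to\zz).$$
Then $H_1(G;\qq)=H_1(X_\infty;\qq)$. A nontrivial finitely generated subgroup of $\Gamma$ lies in a last term of the series, and so maps onto $\zz$. Thus $\Gamma$ is locally indicable, and in particular torsion-free.

Choose a meridian meeting the capped-off surface once, at the base point, and let $t\in\Gamma$ be its class. Base points in $Y_\infty$ are joined along the lift of this meridian. Let $A_{[k,l]}\subset G$ be the image of $\pi_1(M_{[k,l]})$. These subgroups exhaust $G$, and $tA_{[k,l]}t^{-1}=A_{[k+1,l+1]}$.

\subsection{The summands}
Let $N$ and $N_i$ be the sutured manifolds complementary to $F$ and $F_i$. A layer is obtained from $N$ by attaching $D^2\times I$ along the suture. Successive decompositions of $N$ along separating disks, one for each Murasugi sum, give the disjoint union of the $N_i$~\cite{gabai2,juhasz1}. So each layer contains a copy of each $N_i$.

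\begin{lemma}\label{lem:inject}
We have $H^1(G;\qq)\ne0$, and each nonzero class in it is nonzero on every $S_k$. If $F_i$ is special, then $H_1(N_i;\qq)\to H_1(G;\qq)$ is injective for the copy of $N_i$ in any layer.
\end{lemma}

\begin{proof}
The Seifert matrix $\Theta$ of $F$ is block triangular, with the Seifert matrices $\Theta_i$ of the $F_i$ on the diagonal. For a fiber surface, $\Theta_i$ is unimodular. For a special surface, $\Theta_i+\Theta_i^T$ is a Goeritz matrix of an alternating diagram and is definite. So $\Theta$ is invertible over $\qq$, and $H_1(S_k;\qq)\cong H_1(Y_\infty;\qq)$.

The map $H_1(Y_\infty;\qq)\to H_1(G;\qq)$ is onto, and the nonsingular Blanchfield form vanishes on its kernel~\cite[Theorem 4.4]{cot}. This proves the first statement.

Write $x\in H_1(N;\qq)$ in the basis dual to that of $H_1(F)$. Up to conventions of sign and transposition, its Blanchfield self-pairing is the class of
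$$\rho(t)=(1-t)\,x^T(t\Theta-\Theta^T)^{-1}x$$
in $\qq(t)/\qq[t^{\pm1}]$~\cite{kearton}. Suppose that $x$ dies in $H_1(G;\qq)$. Then $\rho$ is a Laurent polynomial. It is finite at $0$ and $\infty$, so it is constant, and $\rho(1)=0$. Hence $x^T\Theta^{-1}x=-\rho(0)=0$. A loop in $N_i$ has linking number zero with the curves on the other summands. So for $x\in H_1(N_i;\qq)$ we get $x^T\Theta_i^{-1}x=0$, and definiteness gives $x=0$.
\end{proof}

\begin{lemma}\label{lem:sfh}
If $F_i$ is special, there is a finite set $\cale_i$ of nonzero classes in $H_1(N_i;\qq)$ with the following property. Every class in $H^1(N_i;\zz)$ that vanishes on no member of $\cale_i$ is dual to a surface that decomposes $N_i$ into a product sutured manifold.
\end{lemma}

\begin{proof}
The manifold $N_i$ is a taut sutured handlebody, and it is strongly balanced because its boundary is connected. Its sutured Floer homology is $0$ or $\zz$ in each $\mathrm{Spin}^c$ structure~\cite{fjr,jkr}. Let $\cale_i$ consist of the differences of distinct $\mathrm{Spin}^c$ structures with nonzero homology.

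Juh\'asz~\cite[Theorem 4.11]{juhasz2} proves the following for a taut, strongly balanced sutured manifold with $H_2=0$. Every integral class in $H^1$ is dual to a surface giving a taut decomposition, and the sutured Floer homology of the result is the summand of the original homology on which the class is extremal. For a class as in the statement, this summand is $\zz$. A taut balanced sutured manifold with sutured Floer homology $\zz$ is a product~\cite{juhasz1}.
\end{proof}

\subsection{Admissible pairs}
Let $Z$ be a stack. A pair $(v,f)$ on $Z$ is \emph{admissible} if the following hold.
\begin{itemize}
\item The vector field $v$ is transverse to each $S_j\subset Z$ and points toward increasing $j$.
\item The smooth map $f\co Z\to\rr/\zz$ satisfies $df(v)>0$ everywhere.
\item The class of $f$ is pulled back from a nonzero homomorphism $\alpha\co G\to\qq$.
\end{itemize}
The restriction of an admissible pair to a smaller stack is admissible.

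\begin{proposition}\label{prop:flow}
Every stack $Z$ has an admissible pair.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:inject}, there is a nonzero $\alpha\in H^1(G;\qq)$ that vanishes on no member of any $\cale_i$ in any of the finitely many layers of $Z$. Scale it to be integral on $Z$. In each layer, Lemma~\ref{lem:sfh} gives a surface in $N_i$, dual to $\alpha$, that decomposes $N_i$ into a product. When $F_i$ is a fiber, $N_i$ is already a product and no surface is needed.

Consider nowhere zero vector fields on a sutured manifold that enter through $R_-$, leave through $R_+$, and are tangent to the sutured annuli. After a surface decomposition, such a field on the result glues back to such a field on the original manifold, positively transverse to the surface. This is the gluing that underlies Gabai's construction of foliations~\cite{gabai1}. Starting from the product fields, we obtain a field on $N$ that is transverse to the Murasugi disks and to the surfaces just chosen.

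Let $\omega_0$ be a closed form representing $\alpha$. We claim that $\int\omega_0(v)\,d\nu>0$ for every invariant probability measure $\nu$ of this field $v$. A recurrent orbit cannot cross a separating transverse surface, so we may assume that $\nu$ is carried by orbits that stay in one $N_i$. Each such orbit crosses the decomposing surface of $N_i$ within a bounded time. The integral depends only on the class of $\omega_0$ in $N_i$, and it is positive for a Thom form of that surface. This proves the claim.

In particular, the sutured annulus of $N$ contains no closed orbit, because $K$ is null-homologous in $N$. By the Poincar\'e--Bendixson theorem, all orbits in this annulus run from $R_-$ to $R_+$. So the field extends over $D^2\times I$ as a product field. Join the fields on the layers to obtain $v$ on $Z$. The claim still holds, because the $S_j$ separate.

We finish with the argument of Sullivan~\cite{sullivan}. If no smooth function $h$ satisfied $(\omega_0+dh)(v)>0$ everywhere, the Hahn--Banach theorem would give a probability measure $\nu$ on $Z$ with $\int dh(v)\,d\nu=0$ for all $h$ and $\int\omega_0(v)\,d\nu\le0$. The first condition says that $\nu$ is invariant, contradicting the claim. Integrating a positive form $\omega_0+dh$ gives $f$.
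\end{proof}

Let $(v,f)$ be admissible on $Z=M_{[k,l]}$. After adding a constant, $0$ is a regular value of $f$ on each $S_j\subset Z$. Put $\Sigma=f^{-1}(0)$. On the $\zz$-cover $\bar Z$ defined by $f$, there is a proper lift $\bar f\co\bar Z\to\rr$. We call $\bar f^{-1}[p,q]$ a \emph{slab}. Orbits cross a slab in bounded time. So a slab is a product, pinched along its edge, between its \emph{entrance} and its \emph{exit}. The entrance consists of $\bar f^{-1}(p)$ and the part lying over $S_k$. The exit consists of $\bar f^{-1}(q)$ and the part lying over $S_l$.

The surface $\Sigma$ can be enlarged by \emph{spinning}. Take $u\co Z\to[-1,1]$ nondecreasing along orbits, equal to $-1$ near $S_k$, to $1$ near $S_l$, and to $0$ outside thin collars. For an integer $m>0$ the pair $(v,f+mu)$ is admissible. The zero set of $\bar f+mu$ meets each orbit through the slab $\bar f^{-1}[-m,m]$ exactly once, and it meets no other orbit. So the new level surface is a deformation retract of this slab, and the flow identifies it with the exit of the slab.

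\section{Planar covers}\label{sec:planar}

Recall that an oriented surface is planar exactly when any two loops on it have intersection number zero.

\begin{theorem}\label{thm:planar}
For any admissible pair on a stack $Z$, the $G$-cover of $\Sigma$ is planar. The same holds for the exit of every slab $\bar f^{-1}[0,m]$, where $m$ is a positive integer.
\end{theorem}

Since $\Gamma$ is locally indicable, $\qq\Gamma$ embeds in a Hughes-free skew field $\cald$, by Jaikin-Zapirain and L\'opez-\'Alvarez~\cite[Corollary 1.4]{jl}. Write $\cald_A$ for the skew subfield generated by a subgroup $A$. Hughes-freeness means the following. If $A$ is finitely generated, $L$ is the kernel of an epimorphism $A\to\zz$, and $s\in A$ maps to a generator, then the powers of $s$ are linearly independent over $\cald_L$. Consequently $\cald_A$ is the quotient field of the twisted Laurent polynomial ring $\cald_L[s^{\pm1}]$, and it embeds in both of the twisted Laurent series fields $\cald_L((s))$ and $\cald_L((s^{-1}))$. Extending a skew field of coefficients does not change whether homology vanishes.

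\begin{proof}[Proof of Theorem~\ref{thm:planar}]
The second statement follows from the first by spinning. Let $Z=M_{[k,l]}$.

\smallskip\noindent\emph{Step 1. Acyclicity.}
Let $A\subset G$ be any finitely generated subgroup containing $A_{[k,l]}$. Let $L=\ker(\alpha|_A)$, and let $s$ generate $A/L$, with $\alpha(s)>0$. Chains on $Z$ with coefficients in $\cald_L((s))$ are locally finite $\cald_L$-chains on a $\zz$-cover, with support bounded below in the height given by $f$. Each slab deformation retracts onto its exit. So a cycle relative to $S_l$ can be pushed up through one slab after another, and the sum of the resulting homologies is again a chain of this kind. Thus $H_*(Z,S_l;\cald_L((s)))=0$. Reversing the flow gives $H_*(Z,S_k;\cald_L((s^{-1})))=0$.

It follows that $Z$ is acyclic relative to either boundary component, over $\cald_A$ and over $\cald_G$. This applies to a single layer, and hence to all of its translates. Pushing cycles up through the layers gives $H_*(Y;\cald_G((t)))=0$ in the same way. So $H_*(Y;\cald)=0$.

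Since $\pi_1(Y)\to\pi_1(X)$ is onto, $H_0(X;\cald)=H_1(X;\cald)=0$. For the same reason, and by duality, $H_3(X;\cald)=H_4(X;\cald)=0$. As $\chi(X)=0$, we conclude that $H_2(X;\cald)=0$.

\smallskip\noindent\emph{Step 2. Linking numbers.}
Let $\tilde Y\subset\tilde X$ be the $\Gamma$-covers. For a $2$-chain $e$ and a loop $b$ in $\tilde Y$ in general position, put
$$\langle e,b\rangle=\sum_{g\in\Gamma}(e\cdot gb)\,g,$$
and extend left linearly in $e$ to any skew field of coefficients. If $a$ and $b$ are loops in $\tilde Y$ with disjoint images in $Y$, choose $e\in C_2(Y;\cald)$ with $\partial e=a$ and define $\lk(a,b)=\langle e,b\rangle$. Because $Y$ is acyclic, this does not depend on $e$, and it may be computed over any extension of $\cald$.

We have $H_1(\tilde X;\qq)=H_1(\Pi_\infty;\qq)=0$. So $a$ and $b$ bound finite rational chains $c_a$ and $c_b$ in $\tilde X$. The cycle $e-c_a$ is null-homologous over $\cald$, so its equivariant intersection with $c_b$ vanishes. Hence $\lk(a,b)=\pm\sum_g(c_a\cdot gc_b)g$, and
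\begin{equation}\label{eq:finite}
\lk(a,b)\in\qq\Gamma.
\end{equation}

\smallskip\noindent\emph{Step 3. Intersection numbers.}
Let $a$ and $b$ be loops in the interior of one component of the cover of $\Sigma$. Lift $f$ to a real function $\tilde f$ on the preimage of $Z$ in $\tilde Y$, so that $\tilde f$ vanishes on this component and $\tilde f(gx)=\tilde f(x)+\alpha(g)$. Push $a$ slightly forward and backward along the flow to get $a^+$ and $a^-$. Perturb them so that their images in $Y$ miss that of $b$. Using the annulus between $a^-$ and $a^+$, we see that the coefficient of $1\in\Gamma$ in $\lk(a^+,b)-\lk(a^-,b)$ is $\pm a\cdot b$. We show that the coefficient of $1$ in each term is zero.

By Step 1, there is a chain $e_0$ in $Z$, over $\cald_{A_{[k,l]}}$, with $\partial e_0=a^+$ modulo $S_l$. Continue $e_0$ upward through the layers above $Z$, to a chain over $\cald_G((t))$ with boundary $a^+$. The added chains miss all $G$-translates of $b$. So the term of degree zero in the $t$-expansion of $\lk(a^+,b)$ is
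$$\lambda=\sum_{g\in G}(e_0\cdot gb)\,g,$$
where the sum is extended linearly in $e_0$. By~\eqref{eq:finite}, $\lambda\in\qq G$, and $\lambda$ has the same coefficient of $1$ as $\lk(a^+,b)$.

Choose $A$ in Step 1 to contain the support of $\lambda$. Since $H_2(Z,S_l;\cald_L((s)))=0$, we may compute $\lambda$ with any chain over $\cald_L((s))$ that has boundary $a^+$ modulo $S_l$. Pushing $a^+$ up through the slabs gives such a chain $e_1$. It is locally finite, has integer coefficients, and lies in $\{\tilde f>0\}$. The element $\lambda\in\qq A$ is its own Laurent expansion in $s$, so its coefficient of $1$ is $e_1\cdot b$. This is zero because $b\subset\{\tilde f=0\}$.

The same argument applies to $a^-$, using $S_k$, the backward flow, and series in $t^{-1}$ and $s^{-1}$. Thus $a\cdot b=0$.
\end{proof}

\section{Compression bodies}\label{sec:compress}

In this section every space comes with a principal $G$-bundle, called its \emph{cover}, and all gluings respect the covers. A space is \emph{faithful} if every component of its cover is contractible. Equivalently, each of its components is aspherical and has fundamental group injecting into $G$. A compact oriented surface is \emph{$G$-planar} if its cover is planar. This property passes to subsurfaces, and it is preserved by compressing along a curve that lifts to the cover.

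A \emph{compression body on} a surface $U$ is obtained from $U\times[0,1]$ by attaching $2$- and $3$-handles along $U\times0$. Its \emph{outer boundary} is $U=U\times1$, and its \emph{inner boundary} $\partial_-$ is what becomes of $U\times0$. We always require the cover of $U$ to extend over the handles; the extension is then unique. Surfaces may be disconnected or empty, and we suppress collars when gluing.

\begin{lemma}\label{lem:maskit}
If $U$ is $G$-planar, there is a compression body $C(U)$ on $U$ whose inner boundary $U^*$ is faithful. Any such compression body is faithful, and it is unique up to a diffeomorphism fixing $U$.
\end{lemma}

\begin{proof}
Maskit's theorem~\cite{maskit} says that the group of a regular planar cover of a compact orientable surface is normally generated by powers of finitely many disjoint simple closed curves. Since $G$ is torsion-free, the curves themselves lift. Attach $2$-handles along them and cap off all resulting spheres. This gives $C(U)$.

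Now let $C$ be any compression body on $U$ with faithful inner boundary. It is built from $\partial_-C\times I$ and balls by attaching $1$-handles. So its cover is a graph of contractible pieces. A cycle in this graph would give a loop in the cover of $U$ meeting the belt circle of a $1$-handle exactly once, contrary to planarity. Hence $C$ is faithful.

Let $C'$ be a second one. The attaching circles of the $2$-handles of $C$ are null-homotopic in $C'$, so they bound disjoint disks there, by Dehn's lemma. Since $C'$ is irreducible, we get an embedding $C\subset C'$. What remains of $C'$ is a compression body on the incompressible surface $\partial_-C$, and so is a product; compare~\cite{bonahon}.
\end{proof}

Let $S$ be a closed connected oriented surface with a homomorphism $\pi_1(S)\to G$. A subgroup $B\subset G$ \emph{fills} $S$ if it contains the image of $\pi_1(S)$ and $[S]$ maps to zero in $H_2(B;\zz)$.

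\begin{lemma}\label{lem:minimal}
Let $V$ be a compact oriented faithful four-manifold. Let $Z\subset\partial V$ be a compact connected three-manifold with $\pi_1(Z)\to\pi_1(V)$ onto. Let $S$ be a component of $\partial Z$, and let $H$ be the component of $\partial V-\operatorname{int}Z$ containing $S$. If a subgroup $B\subset\pi_1(V)$ fills $S$, then $\partial H=S$ and the image of $\pi_1(H)$ lies in $B$.
\end{lemma}

\begin{proof}
Let $V_B$ be the cover of $V$ with group $B$. The surface $S$ lifts to it, and the lift $S_B$ is null-homologous because $V_B$ is aspherical. The preimage $Z_B$ of $Z$ is connected, and $\pi_1(Z_B)\to B$ is onto. Let $H_B$ be the component of the preimage of $H$ that contains $S_B$.

Suppose that $H_B$ has another boundary component. Join it to $S_B$ by an arc in $H_B$, and close the arc up in $Z_B$. The closing path can be chosen so that the resulting loop bounds a singular disk in $V_B$. The loop meets $S_B$ once in $\partial V_B$, so the disk has intersection number $\pm1$ with $[S_B]\in H_2(V_B)$. This is impossible, as $[S_B]=0$. Hence $\partial H_B=S_B$, and $H_B\to H$ has degree one.
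\end{proof}

We now describe the main construction. Let $Z$ be a compact connected oriented three-manifold with $\partial Z=S\sqcup S'$, where $S$ is connected and $S'$ may be empty. Let $\Sigma\subset Z$ be a properly embedded oriented surface, and put $J=\Sigma\cap S$ and $J'=\Sigma\cap S'$. Let $P$ and $P'$ be $S$ and $S'$ cut open along $J$ and $J'$. Cutting $Z$ along $\Sigma$ gives a manifold $D$ containing two copies $\Sigma_0$ and $\Sigma_1$ of $\Sigma$. Assume the following.
\begin{enumerate}
\item[(a)] The class dual to $\Sigma$ vanishes on the kernel of $\pi_1(Z)\to G$.
\item[(b)] $D$ is a compression body on $Q=\Sigma_1\cup P$, with inner boundary $\Sigma_0\cup P'$.
\item[(c)] For every $m\geq1$, the outer boundary $Q_m=\Sigma_m\cup P_m\cup\dots\cup P_1$ of $m$ consecutive copies of $D$, in the $\zz$-cover dual to $\Sigma$, is $G$-planar.
\item[(d)] No component of $\Sigma^*$ meets both $J$ and $J'$.
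\item[(e)] The image of $\pi_1(Z)$ in $G$ fills $S$.
\end{enumerate}
Let $T$ be the union of the components of $\Sigma^*$ that meet $J$.

\begin{proposition}\label{prop:build}
There is a smooth, compact, oriented, faithful four-manifold $V$ with $Z\subset\partial V$ and $\pi_1(Z)\to\pi_1(V)$ onto. The component $H$ of $\partial V-\operatorname{int}Z$ containing $S$ has these properties.
\begin{enumerate}
\item $H$ is faithful, $\partial H=S$, and $\chi(H)=\chi(V)$.
\item $\pi_1(H)$ is the smallest subgroup of $\pi_1(V)$ that fills $S$.
\item $V$ contains a properly embedded copy of $C(\Sigma)$ that meets $Z$ in $\Sigma$ and $H$ in $T$. Cutting $H$ along $T$ gives $C(T_1\cup P)$, with inner boundary $T_0$.
\item In the $\zz$-cover dual to $C(\Sigma)$, let $V_m$ and $H_m$ be the parts of the preimages of $V$ and $H$ between $C(\Sigma_0)$ and $C(\Sigma_m)$. Then $C(\Sigma_m)\cup H_m$ is the compression body $C(Q_m)$, and its inclusion into $V_m$ is a homotopy equivalence.
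\end{enumerate}
\end{proposition}

\begin{proof}
By (d), $\Sigma^*=T\sqcup T'\sqcup T^c$, where $T'$ is the union of the components meeting $J'$ and $T^c$ is closed. Put
$$C=C(Q),\qquad E=C(T_1\cup P),\qquad E'=C(T_0'\cup P').$$
We can compress $Q$ by starting with $\Sigma_1$, or by starting with $D$. By the uniqueness in Lemma~\ref{lem:maskit}, this gives two decompositions
\begin{equation}\label{eq:two}
C=C(\Sigma_1)\cup E=D\cup C(\Sigma_0)\cup E',
\end{equation}
and two descriptions of the inner boundary:
\begin{equation}\label{eq:inner}
Q^*=\partial_-E\sqcup T_1'\sqcup T_1^c=\partial_-E'\sqcup T_0\sqcup T_0^c.
\end{equation}
Comparing the components that meet $J$, we see that $\partial_-E$ consists of $T_0$ and possibly some closed surfaces.

Define $V$ from $C\times[0,1]$ by identifying $C(\Sigma_0)\times0$ with $C(\Sigma_1)\times1$, using the identity of $C(\Sigma)$, and rounding corners. The part $(D\times0)\cup(Q\times[0,1])$ of the boundary closes up to a copy of $Z$. The rest of $\partial V$ is made from $E\times1$, $E'\times0$ and $Q^*\times[0,1]$, by gluing $\Sigma_1^*\times1$ to $\Sigma_0^*\times0$. Up to homotopy, the pairs $(C,D)$ and $(C(\Sigma),\Sigma)$ have cells only in dimensions $2$ and $3$. So $(V,Z)$ has cells only in dimensions $2$, $3$ and $4$, and $\pi_1(Z)\to\pi_1(V)$ is onto.

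Next we show that $V$ is faithful. The space $V_m$ is a chain of $m$ copies of $C\times[0,1]$. Collapsing the interval factors and applying the first decomposition in~\eqref{eq:two} to each copy, we obtain a homotopy equivalence
\begin{equation}\label{eq:chain}
V_m\simeq C(\Sigma_m)\cup E_m\cup\dots\cup E_1.
\end{equation}
Here $E_m$ is attached along $T_m\subset\Sigma_m^*$, and $E_{i-1}$ is attached along $T_{i-1}\subset\partial_-E_i$. The right side is a compression body on $Q_m$. Each component of its inner boundary is a copy of a component of $\Sigma^*$ or of $\partial_-E$, and so is faithful. By (c) and Lemma~\ref{lem:maskit}, $V_m$ is faithful. Translates of the $V_m$ exhaust the $\zz$-cover of $V$, which is therefore faithful. By (a), each component of the cover of $V$ factors through the $\zz$-cover. Hence $V$ is faithful.

By (e) and Lemma~\ref{lem:minimal}, $\partial H=S$. We deduce that $\partial_-E$ has no closed component. Suppose that $U_1$ is one. By~\eqref{eq:inner}, either $U_1\subset\partial_-E'$ or $U_1\subset T_0^c$. In the second case it is glued to a component $U_2$ of $T_1^c\subset Q^*$, and the same alternative applies to $U_2$. The surfaces $U_1,U_2,\dots$ are distinct, because the gluing is injective and $U_1\not\subset T_1^c$. So the sequence ends in $\partial_-E'$. Every component of $E$ meets $P$, and every component of $E'$ meets $P'$. Thus $H$ meets $S'$, which is a contradiction.

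So $\partial_-E=T_0$, and $H$ is $E$ with $T_0$ glued to $T_1$. This proves (3), and (4) follows from~\eqref{eq:chain}. The manifold $H_m=E_m\cup\dots\cup E_1$ is a compression body on $T_m\cup P_m\cup\dots\cup P_1$, with inner boundary $T_0$. Its outer boundary is a union of components of a compression of $Q_m$, so it is $G$-planar. Hence each $H_m$ is faithful, and so is $H$. Moreover,
$$\chi(V)=\chi(C)-\chi(C(\Sigma))=\chi(E)-\chi(T)=\chi(H).$$
This proves (1). Finally, $\pi_1(H)$ fills $S=\partial H$, so (2) follows from Lemma~\ref{lem:minimal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{A canonical filling of the Seifert surface}
The manifold $Y$ bounds $X$ over $\Gamma$, so $[Y]=0$ in $H_3(\Gamma;\zz)$. The map $H_3(\Gamma)\to H_2(G)$ in the Wang sequence sends $[Y]$ to $\pm[S_0]$. Hence $[S_0]=0$ in $H_2(G)$. The groups $A_{[-m,m]}$ exhaust $G$, so one of them fills $S_0$. It then also fills the homologous surface $S_m$. After translating, we find $n_0\geq1$ such that $A_{[-n,0]}$ fills $S_0$ for all $n\ge n_0$.

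Fix $n\ge n_0$ and an admissible pair $(v,f)$ on $M_{[-n,1]}$. Let $Z=M_{[-n,0]}$, with $S=S_0$, $S'=S_{-n}$ and $\Sigma=Z\cap f^{-1}(0)$.

\begin{lemma}\label{lem:split}
After spinning, $(Z,\Sigma)$ satisfies conditions {\rm(a)--(e)}.
\end{lemma}

\begin{proof}
Condition (a) is part of admissibility, (b) holds because $D$ is a slab, (c) is Theorem~\ref{thm:planar}, and (e) holds by the choice of $n$. These persist under spinning. Extending $u$ by the constant $1$, the spun pair remains admissible on $M_{[-n,1]}$.

For (d), put $A=A_{[-n,0]}$, and let $\bar B$ be the $\zz$-cover of $K(A,1)$ defined by $\alpha$. The map $H_2(A)\to H_1(\bar B)$ in the Wang sequence sends $[S_0]$ to the class of a lift of $J$, up to sign. So this class is zero. The group $H_1(\bar B)$ is the quotient of $H_1(\bar Z)$ by the classes of loops that die in $G$. Hence, within some slab $\bar f^{-1}[-m,m]$, the lift of $J$ is homologous to a finite sum of such loops.

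Spin $m$ times. The new surface $\Sigma$ is a deformation retract of this slab, and all lifts of $J$ in the slab are homologous there. So $[J]=0$ in $H_1(C(\Sigma))$. The map $H_1(\Sigma^*)\to H_1(C(\Sigma))$ is injective, so $[J]=0$ in $H_1(\Sigma^*)$. Since $J$ is a union of boundary components of $\Sigma^*$, with the boundary orientation, this gives (d).
\end{proof}

Proposition~\ref{prop:build} now gives a faithful four-manifold, which we call $W$, with $\pi_1(W)=A_{[-n,0]}$. It also gives a faithful three-manifold $H\subset\partial W$ with $\partial H=S_0$, containing the surface $T$. Put $B=\pi_1(H)\subset G$.

\begin{lemma}\label{lem:canonical}
The group $B$ does not depend on $n\geq n_0$ or on the admissible pair. For every $n\ge n_0$, it is the smallest subgroup of $A_{[-n,0]}$ that fills $S_0$.
\end{lemma}

\begin{proof}
For a given $n$, this characterization is part (2) of Proposition~\ref{prop:build}, and it does not involve the pair. Let $B_n$ be the resulting group. Since $B_n\subset A_{[-n-1,0]}$ fills $S_0$, we have $B_{n+1}\subset B_n$. Then $B_{n+1}\subset A_{[-n,0]}$ fills $S_0$, so $B_n\subset B_{n+1}$.
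\end{proof}

\subsection{Crossing one layer}
Let $M=M_{[0,1]}$ and $\Sigma^M=M\cap f^{-1}(0)$. Put
$$Z'=H\cup_{S_0}M,\qquad \Sigma'=T\cup\Sigma^M,$$
so that $\partial Z'=S_1$. We check the conditions of Proposition~\ref{prop:build} for $(Z',\Sigma')$.

The class dual to $C(\Sigma)$ in $W$ restricts to $\alpha$ on $Z$. So it equals $\alpha$ on $\pi_1(W)$, and in particular on $H$. This gives (a).

For (b), let $P$ and $P^+$ be $S_0$ and $S_1$ cut along the zero set of $f$. Cutting $M$ along $\Sigma^M$ gives a product from $\Sigma^M_1\cup P^+$ to $\Sigma^M_0\cup P$. Cutting $H$ along $T$ gives a compression body from $T_1\cup P$ to $T_0$. Their union along $P$ is a compression body from $\Sigma_1'\cup P^+$ to $\Sigma_0'$.

For (c), let $Q_m^+$ be the exit of the slab $\bar f^{-1}[0,m]$ for the stack $M_{[-n,1]}$. It is $G$-planar by Theorem~\ref{thm:planar}. The surface $Q_m'$ in condition (c) is obtained from $Q_m^+$ by replacing $\Sigma$ with $T$. So it is a union of components of a compression of $Q_m^+$, and it is $G$-planar. Conditions (d) and (e) are automatic, since $S_1$ is the whole boundary of $Z'$.

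We obtain a faithful four-manifold $V$ with
$$\pi_1(V)=A':=\langle B,A_{[0,1]}\rangle,$$
and a faithful three-manifold $H'$ with $\partial H'=S_1$ and $\chi(H')=\chi(V)$. One component of $\partial V$ is $H\cup M\cup H'$. The group $A'$ is independent of all choices.

\begin{lemma}\label{lem:periodic}
We have $\pi_1(H')=tBt^{-1}$. The deck transformation $S_0\to S_1$ extends to a diffeomorphism $h\co H\to H'$ that induces conjugation by $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:canonical}, $tBt^{-1}$ is the smallest subgroup of $A_{[-n,1]}$ that fills $S_1$. Since $\pi_1(H')\subset A'\subset A_{[-n,1]}$ fills $S_1$, we have $tBt^{-1}\subset\pi_1(H')\subset A'$. But $\pi_1(H')$ is the smallest subgroup of $A'$ that fills $S_1$, so equality holds.

Both $H$ and $H'$ are aspherical. So the deck transformation extends to a homotopy equivalence $H\to H'$ inducing conjugation by $t$. By the three-dimensional Poincar\'e conjecture, both manifolds are irreducible, and since they have boundary they are Haken. Waldhausen's theorem says that a homotopy equivalence of orientable Haken manifolds that restricts to a diffeomorphism of the boundaries is homotopic, relative to the boundary, to a diffeomorphism~\cite[Theorem 13.6]{hempel}.
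\end{proof}

\begin{lemma}\label{lem:amalgam}
For every $n\geq n_0$, the natural map $A_{[-n,0]}*_BA'\to G$ is injective.
\end{lemma}

\begin{proof}
The amalgam is the fundamental group of $W\cup_HV$, so it suffices to show that this space is faithful. Its $\zz$-cover defined by $\alpha$ is exhausted by translates of the spaces $W_m\cup_{H_m}V_m$. Applying part (4) of Proposition~\ref{prop:build}, first to $W$ and then to $V$, gives
$$W_m\cup_{H_m}V_m\ \simeq\ C(\Sigma_m)\cup_{T_m}V_m\ \simeq\ C(\Sigma_m)\cup_{T_m}C(Q_m').$$
The last space is a compression body on $Q_m^+$ with faithful inner boundary. It is faithful by Lemma~\ref{lem:maskit}.
\end{proof}

\subsection{Closing up}
Form the smooth oriented four-manifold $X_0$ from $V$ by gluing $H$ to $H'$ with $h$. The layer $M$ closes up to a boundary component $Y$. Since $V$, $H$ and $H'$ are faithful, $X_0$ is aspherical, and $\pi_1(X_0)$ is the HNN extension of $A'$ that conjugates $B$ to $tBt^{-1}$. There is a homomorphism
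$$\phi\co\pi_1(X_0)\to\Gamma$$
that is the inclusion on $A'$ and sends the meridian to $t$. It extends the given epimorphism $\pi_1(Y)\to\Gamma$.

We claim that $\phi$ is an isomorphism. The kernel of $\pi_1(X_0)\to\zz$ is the amalgam of the infinite chain of groups $A'_k=t^kA't^{-k}$, in which $A_{k-1}'$ and $A_k'$ are amalgamated along $t^kBt^{-k}$. We show by induction that the amalgam of any $m$ consecutive groups injects into $G$. This is clear for $m=1$. Suppose that the amalgam of $A'_{-m},\dots,A'_{-1}$ injects. Its image $G_m$ contains $B$ and lies in $A_{[-n,0]}$ for $n=m+n_0$. So $G_m*_BA'$ is a subgroup of $A_{[-n,0]}*_BA'$, which injects by Lemma~\ref{lem:amalgam}. Conjugating by powers of $t$ completes the induction and proves the claim.

Thus $X_0$ is a $K(\Gamma,1)$, and $\pi_1(Y)\to\pi_1(X_0)$ is onto. Since $[Y]=0$ in $H_3(\Gamma)=H_3(X_0)$, the manifold $Y$ is the entire boundary of $X_0$.

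The group $H_1(X_0)$ is a quotient of $H_1(Y)=\zz$ and maps onto $\zz$, so it is $\zz$. From $H_1(X_0,Y)=0$ and duality, $H_3(X_0)=0$ and $H_2(X_0)$ is torsion-free. Finally,
$$\chi(X_0)=\chi(V)-\chi(H')=0,$$
so $H_2(X_0)=0$.

Attach a $2$-handle to $X_0$ along the meridian, so as to undo the zero-surgery. The result is smooth and acyclic, and its boundary is $S^3$. It is simply connected because the meridian normally generates $\pi_1(Y)$. The cocore of the handle is a smooth disk bounded by $K$, with exterior $X_0$. This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:alt}. \qed

\subsection{Proofs of the corollaries}
If there is no exotic four-sphere, then every smooth homotopy four-ball is diffeomorphic to $B^4$. Every class in $\calc_a$ is represented by an alternating knot~\cite{flz}. So Corollary~\ref{cor:question} follows from Theorem~\ref{thm:alt}.

A cyclic cover of prime power order of a homology ball, branched over a disk, is a rational homology ball. This gives the first statement of Corollary~\ref{cor:covers}. For the second, glue the rational ball bounded by the double branched cover to the definite manifold determined by a checkerboard surface, and apply Donaldson's diagonalization theorem. \qed

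\section{Questions}

The homotopy ribbon hypothesis was used in an essential way to show that the image of the fundamental group of some stack fills $S_0$. For an arbitrary slice disk, $S_0$ is null-homologous in $G$, but the stacks need not generate $G$.

\begin{question}
Is every topologically slice alternating knot topologically homotopy ribbon?
\end{question}

The other hypothesis in Corollary~\ref{cor:question} is needed only for the homotopy balls constructed above. For fibered knots these are the Casson--Gordon balls, which are not known to be standard in general.

\begin{question}
For alternating knots, can the homotopy ball in Theorem~\ref{thm:alt} be chosen to be diffeomorphic to $B^4$?
\end{question}

The results of~\cite{flz} also hold for quasi-alternating knots. Our argument applies to any knot for which the conclusions of Proposition~\ref{prop:flow} and of the first sentence of Lemma~\ref{lem:inject} hold. However, our proof of that proposition relies on the definite summands of the Seifert surface.

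\begin{question}
Does Theorem~\ref{thm:alt} hold for quasi-alternating knots?
\end{question}

\begin{thebibliography}{99}

\bibitem{ar} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

\bibitem{altman} I.~Altman, \emph{The sutured Floer polytope and taut depth-one foliations}, Algebr. Geom. Topol. 14 (2014).

\bibitem{bonahon} F.~Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{cg} A.~Casson and C.~McA.~Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983).

\bibitem{cp} J.~C.~Cha and M.~Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016).

\bibitem{cot} T.~Cochran, K.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem{cromwell} P.~Cromwell, \emph{Homogeneous links}, J. London Math. Soc. 39 (1989).

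\bibitem{dg} N.~Dunfield and S.~Gong, \emph{Ribbon concordances and slice obstructions: experiments and examples}, arXiv:2512.21825.

\bibitem{fm} P.~Feller and D.~McCoy, \emph{On 2-bridge knots with differing smooth and topological slice genera}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{fq} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem{fjr} S.~Friedl, A.~Juh\'asz and J.~Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. 4 (2011).

\bibitem{flz} S.~Friedl, C.~Livingston and R.~Zentner, \emph{Knot concordances and alternating knots}, arXiv:1512.08414.

\bibitem{ft} S.~Friedl and P.~Teichner, \emph{New topologically slice knots}, Geom. Topol. 9 (2005).

\bibitem{gabai1} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem{gabai2} D.~Gabai, \emph{The Murasugi sum is a natural geometric operation}, Contemp. Math. 20 (1983).

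\bibitem{hempel} J.~Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem{jl} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem{juhasz1} A.~Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).

\bibitem{juhasz2} A.~Juh\'asz, \emph{The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. 14 (2010).

\bibitem{jkr} A.~Juh\'asz, T.~K\'alm\'an and J.~Rasmussen, \emph{Sutured Floer homology and hypergraphs}, Math. Res. Lett. 19 (2012).

\bibitem{kearton} C.~Kearton, \emph{Blanchfield duality and simple knots}, Trans. Amer. Math. Soc. 202 (1975).

\bibitem{koch} D.~Kochloukova, \emph{Some Novikov rings that are von Neumann finite and knot-like groups}, Comment. Math. Helv. 81 (2006).

\bibitem{liv} C.~Livingston, \emph{Computations of the Ozsv\'ath--Szab\'o knot concordance invariant}, Geom. Topol. 8 (2004).

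\bibitem{maskit} B.~Maskit, \emph{A theorem on planar covering surfaces with applications to 3-manifolds}, Ann. of Math. 81 (1965).

\bibitem{mz} M.~Miller and A.~Zupan, \emph{Equivalent characterizations of handle-ribbon knots}, arXiv:2005.11243.

\bibitem{sullivan} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\end{thebibliography}

\end{document}
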